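\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\dist}{dist}

\title{Approximating the Fr\'echet nearest neighbour when no curve is \texorpdfstring{$c$}{c}-packed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Known data structures for fast nearest neighbour search under the Fr\'echet distance restrict the curves, use resources superpolynomial in the number~$k$ of vertices, or lose a factor linear in~$k$. We avoid all three concessions. For~$n$ arbitrary curves in~$\mathbb R^d$ and constants~$d$ and~$\rho>0$, we give a deterministic data structure that returns an $O(\log k)$-approximate nearest neighbour. It uses $n^{1+\rho}\Phi$ space and $\Phi\log n$ query time, where~$\Phi$ is polynomial in~$k$ and in the bit length of a coordinate. The result holds for both the continuous and the discrete Fr\'echet distance.
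\end{abstract}

\section{Introduction}

The Fr\'echet distance compares two curves while respecting the order of their points. Two walkers traverse one curve each without ever stepping back, and the distance is the smallest gap that they can stay within throughout. It can be computed in roughly quadratic time~\cite{AG,EM}. Under standard fine-grained hypotheses, no strongly subquadratic algorithm achieves a factor below~$3$~\cite{Bri,BOS}.

One response has been to restrict the input. A curve is $c$-packed if its length inside every ball of radius~$r$ is at most~$cr$. Two such curves can be compared in nearly-linear time up to a factor of $1+\varepsilon$~\cite{DHW}. Gudmundsson, Mai and Wong~\cite{GMW} showed that one $c$-packed curve is enough. Their decider is a data structure that preprocesses the $c$-packed curve and accepts an arbitrary query curve. They asked how far the assumption can be weakened, and for which related problems.

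For a single pair of curves, the assumption can now be dropped at the price of a constant factor. Cheng, Huang and Zhang~\cite{CHZ} obtained a constant factor in strongly subquadratic time, van der Horst and Ophelders~\cite{HO} improved the factor to $3+\varepsilon$, and Huang, Wang and Zhang~\cite{HWZ} obtained a constant factor in $O(n^{1+\varepsilon})$ time.

In many applications, however, a query curve must be compared with a whole database. A faster distance algorithm still leaves a scan over all~$n$ stored curves. Data structures that avoid the scan have been studied since the work of Indyk~\cite{Ind02} in 2002, but their cost grows very quickly with the number~$k$ of vertices. To our knowledge, with polynomial space and with query time polynomial in~$k$ and $\log n$, the best approximation factor for arbitrary curves is linear in~$k$~\cite{DS,DP}. This is so even on the real line.

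\begin{problem}\label{problem:main}
Can $n$ arbitrary curves with~$k$ vertices be stored in polynomial space, so that a $\mathrm{polylog}(k)$-approximate nearest neighbour under the Fr\'echet distance can be found in $\mathrm{poly}(k,\log n)$ time?
\end{problem}

We answer Problem~\ref{problem:main} positively for coordinates of polylogarithmic bit length. Let the coordinates be integers in $[-U,U]$, and fix~$d$ and $\rho\in(0,1]$. Our data structure has approximation factor $O(\rho^{-1}\log k)$, space $O(n^{1+\rho}\Phi)$ and query time $O(\Phi\log n)$, where $\Phi=(k\log U)^{O(1/\rho)}$. It is deterministic, its preprocessing time is polynomial, and it handles both the continuous and the discrete distance. Only the query must have at most~$k$ vertices, and the stored curves may be much longer. The formal statement is Theorem~\ref{theorem:main}. We also obtain a polylogarithmic factor in high-dimensional Euclidean space (Corollary~\ref{corollary:euclid}), and a data structure for searching the subcurves of one arbitrary curve (Corollary~\ref{corollary:subcurve}).

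\subsection{Related work}

For the discrete distance, Indyk~\cite{Ind02} cuts curves into blocks and searches in a product of metrics. With~$t$ levels of blocks, his factor is $(\log k+\log\log n)^{O(t)}$ and his space is exponential in~$k^{1/t}$. Driemel and Silvestri~\cite{DS} use locality-sensitive hashing to obtain a factor of~$O(k)$ in nearly-linear space. Their smaller factors cost superpolynomial space. Emiris and Psarros~\cite{EP} and Filtser, Filtser and Katz~\cite{FFK} reach $1+\varepsilon$ with space exponential in~$k$.

For the continuous distance on the line, Driemel and Psarros~\cite{DP} give an $O(k)$-approximation in nearly-linear space. Constant factors with an exponential dependence on~$k$ are known on the line~\cite{DP,BDNP} and in~$\mathbb R^d$~\cite{CH}. Conradi, Driemel and Kolbe~\cite{CDK} treat curves in doubling spaces, including $c$-packed curves. Further results on $c$-packed curves include map matching queries~\cite{GSW} and a simpler and faster algorithm for the setting of~\cite{GMW}, given in~\cite{CHHO}.

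Some loss appears to be necessary. Under the Orthogonal Vectors Hypothesis, polynomial preprocessing and strongly sublinear query time are incompatible with a factor below~$3$ for long curves in the plane~\cite{BDNP}. Moreover, the discrete Fr\'echet distance contains every bounded subset of~$\ell_\infty^k$. There, Indyk~\cite{Ind01} achieves a factor of $O(\log\log k)$, which is optimal for deterministic decision trees~\cite{ACP}.

We borrow several ideas. Blocks and the enumeration of subcurves come from~\cite{Ind02}. The principle that a data set either has a dense cluster or can be split with little duplication comes from~\cite{Ind01}. Trading a slightly larger radius for fewer centres is familiar from sparse covers~\cite{AP}, and our simplification is a variant of the greedy method of~\cite{AHMW}. Our contribution is to combine blocks so that each level \emph{adds} a constant to the error instead of multiplying it. This lets us afford $\log k$ levels, and hence polynomial space. A second ingredient is a discretisation of the continuous distance whose size is only logarithmic in the edge lengths.

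\subsection{Notation}

We work on a real RAM with the floor function, and logarithms are in base~$2$. Unless stated otherwise, $\|\cdot\|$ is the $\ell_\infty$ norm on~$\mathbb R^d$, and all lengths are measured in this norm. It agrees with the Euclidean norm up to a factor of~$\sqrt d$. Throughout, $k\ge2$, and $\rho\in(0,1]$ is fixed.

A curve $P=p_1\ldots p_m$ is a nonempty sequence of vertices in~$\mathbb R^d$. A \emph{window} of~$P$ is a nonempty contiguous subsequence, and $PQ$ is the concatenation of the sequences~$P$ and~$Q$. We also view~$P$ as a piecewise linear map on $[1,m]$, and write $P\langle s,t\rangle$ for its restriction to $[s,t]$.

A \emph{matching} of two curves is a pair of continuous non-decreasing surjections from $[0,1]$ onto their domains. Its cost is the largest distance between two matched points. The Fr\'echet distance~$d_F$ is the minimum cost of a matching. The discrete Fr\'echet distance is defined likewise, except that only vertices are matched and each step advances by one vertex on one or both curves. We write $\dist$ in statements that hold for either distance.

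\begin{fact}[\cite{AG,EM}]\label{fact:basic}
The following hold for both distances.
\begin{enumerate}[a)]
\item The triangle inequality holds, and an optimal matching exists.
\item $\dist(AB,A'B')\le\max\{\dist(A,A'),\dist(B,B')\}$. In particular, the distance between two segments is the larger of the distances between corresponding endpoints.
\item For curves with $a$ and~$b$ vertices, one can decide in $O(dab)$ time whether their distance is at most a given value.
\end{enumerate}
\end{fact}

For the continuous distance, part~b) matches the two connecting edges linearly.

\section{Decision data structure}\label{section:decision}

We first consider a fixed radius~$r$. Given a query curve~$Q$, an \emph{$\alpha$-approximate decider} either $(i)$~returns a stored curve~$P$ with $\dist(P,Q)\le\alpha r$, or $(ii)$~correctly reports that every stored curve is at distance more than~$r$ from~$Q$. Section~\ref{section:optimisation} removes the fixed radius.

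We begin by simplifying the curves (Section~\ref{section:simplification}). We then arrange that every window of the query is close to one of polynomially many windows of its neighbour (Section~\ref{section:alignment}). The search tree in Section~\ref{section:tree} uses only this property, and Section~\ref{section:complete} assembles the decider. We scale so that $r=1$, and let $\Delta\ge2$ bound the diameter of each stored curve.

\subsection{Simplification}\label{section:simplification}

\begin{lemma}\label{lemma:simplification}
Let~$Z$ be a curve with~$m$ vertices and diameter $O(\Delta)$. We can cut~$Z$ at points $a_0,\ldots,a_\ell$ into consecutive pieces $Z_1,\ldots,Z_\ell$, in $O(dm\log(m\Delta))$ time per piece, so that:
\begin{enumerate}[a)]
\item $d_F(Z_i,a_{i-1}a_i)\le5$ for all~$i$;
\item under any matching of cost at most~$1$ between~$Z$ and a curve~$Y$, the subcurve matched to~$Z_i$ has a vertex of~$Y$ in its interior, for all $i<\ell$.
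\end{enumerate}
In particular, if such a curve~$Y$ has at most~$k$ vertices, then so does $A=a_0\ldots a_\ell$.
\end{lemma}

\begin{proof}
Suppose the current piece starts at parameter~$s$, and let $\varphi(t)=d_F(Z\langle s,t\rangle,Z(s)Z(t))$. If $\varphi(m)\le5$, the rest of~$Z$ is the last piece. Otherwise, bisect by arc length to find $t<t'$ at arc length at most~$1$ from each other with $\varphi(t)\le5<\varphi(t')$. End the piece at~$t$. Passing from~$t$ to~$t'$ moves both the subcurve and its chord by Fr\'echet distance at most~$1$, so $\varphi(t)>3$.

If the subcurve of~$Y$ matched to this piece were a segment, it would be within distance~$1$ of both the piece and its chord. This would give $\varphi(t)\le2$, so~b) holds. Finally, $Y$ has at most $k-2$ interior vertices, so $\ell-1\le k-2$.
\end{proof}

For the discrete distance we use the simplification of~\cite{DHW}. Keep the first vertex, and then keep each vertex that is at distance more than~$2$ from the last kept vertex. The result is within discrete distance~$2$ of~$Z$. Under a matching of cost at most~$1$, two consecutive kept vertices cannot share a partner. Hence, if~$Z$ is within distance~$1$ of a curve with at most~$k$ vertices, then at most~$k$ vertices are kept.

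\subsection{Alignment}\label{section:alignment}

\begin{definition}
A curve~$B$ is \emph{$\beta$-aligned} with a curve~$X$ if $\dist(B,X)\le\beta$, every vertex of~$B$ is within distance~$\beta$ of a vertex of~$X$, and every window of~$B$ is within distance~$\beta$ of a window of~$X$.
\end{definition}

For the discrete distance, $\dist(B,X)\le\beta$ already implies that~$B$ is $\beta$-aligned with~$X$, since we may restrict an optimal matching. For the continuous distance it does not, because a vertex of~$B$ may be matched to any point of a long edge. We repair this by sliding the vertices of the query onto dyadic grids. The stored curve can anticipate the grid points that may be used.

Call a point on an edge~$f$ of~$X$ \emph{marked} in two cases. First, the endpoints of~$f$ are marked. Second, let $1\le j\le d$, and let~$\lambda$ be a power of two with $1\le\lambda\le\Delta$. If the $j$-th coordinate is not constant on~$f$, mark each point of~$f$ whose $j$-th coordinate is a multiple of~$\lambda$ and which is within distance~$8\lambda$ of an endpoint of~$f$. Let~$X^+$ be~$X$ with all marked points inserted as vertices. Each choice of endpoint, $j$ and~$\lambda$ gives at most~$17$ points. So if~$X$ has at most~$k$ vertices, then~$X^+$ has $O(kd\log\Delta)$ vertices.

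\begin{lemma}\label{lemma:alignment}
Let~$Q$ have at most~$k$ vertices and diameter at most $\Delta+2$. In $O(dk^2\log(k\Delta))$ time we can compute a curve~$B$ with at most~$k$ vertices and $d_F(Q,B)\le55$ that has the following property. For every curve~$X$ with $d_F(X,Q)\le1$, the curve~$B$ is $116$-aligned with~$X^+$.
\end{lemma}

\begin{proof}
First, we construct~$B$. Apply Lemma~\ref{lemma:simplification} to~$Q$ to obtain $A=a_0\ldots a_\ell$. Taking $Y=Q$ shows that~$A$ has at most~$k$ vertices. Let $e_i=a_{i-1}a_i$ have length~$|e_i|$ and unit direction~$u_i$. For $0<i<\ell$, define
\[
s_i=\min\left\{|e_i|,\ |e_{i+1}|,\ \frac{50}{\|u_{i+1}-u_i\|}\right\},
\]
where $50/0=\infty$, and $s_i=0$ if either edge has length zero. If $s_i<48$, set $b_i=a_i$. Otherwise, let $\lambda\ge16$ be the largest power of two with $\lambda\le s_i/2$, and let~$j$ be a coordinate in which~$u_{i+1}$ equals~$\pm1$. Choose $b_i=a_i+x_iu_{i+1}$ with $0\le x_i\le s_i/2$, so that the $j$-th coordinate of~$b_i$ is a multiple of~$\lambda$. Note that $s_i<4\lambda$ and $\lambda\le\Delta$. Set $b_0=a_0$, $b_\ell=a_\ell$ and $B=b_0\ldots b_\ell$.

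The points~$b_i$ lie on~$A$ in order. We claim that each edge $b_{i-1}b_i$ is within Fr\'echet distance~$50$ of the part $b_{i-1}a_ib_i$ of~$A$. This is trivial if $b_i=a_i$. Otherwise, the point $\tilde b=a_i+x_iu_i$ is within distance~$25$ of~$b_i$. The segment $b_{i-1}\tilde b$ passes through~$a_i$, so it is within distance~$25$ of both curves. This proves the claim, and gives $d_F(Q,B)\le55$.

Second, we locate vertices of~$X$. By Lemma~\ref{lemma:simplification}, there is a matching of cost at most~$6$ between~$X$ and~$A$ in which every edge of~$A$ is matched to a subcurve containing a vertex of~$X$. For the last edge, this is the final vertex. Fix this matching. For $0<i<\ell$, let~$A_i$ be the part of~$A$ within arc length~$s_i$ of~$a_i$. We show that the subcurve matched to~$A_i$ contains a vertex of~$X$.

This is clear if $s_i=|e_i|$ or $s_i=|e_{i+1}|$. Otherwise, the chord of~$A_i$ consists of the points $a_i+s_iz_\theta$, where $z_\theta=\theta u_{i+1}-(1-\theta)u_i$ and $\theta\in[0,1]$. The triangle inequality gives both
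\[
\|z_\theta\|\ge|2\theta-1|\qquad\text{and}\qquad\|z_\theta\|\ge\tfrac12\|u_{i+1}-u_i\|-|2\theta-1|.
\]
Adding these gives $\|z_\theta\|\ge\|u_{i+1}-u_i\|/4$, so~$a_i$ is at distance at least~$12.5$ from the chord. If~$A_i$ were matched to a segment, that segment would be within distance~$6$ of the chord, and~$a_i$ would be within distance~$12$ of the chord. This is a contradiction.

Third, we round to marked points. Let $p=X(\tau_i)$ be matched to~$b_i$, and let~$f$ be an edge of~$X$ containing the parameter~$\tau_i$. We show that~$f$ has a marked point within distance~$60$ of~$p$. The subcurve matched to~$A_i$ contains both~$p$ and a vertex of~$X$, so it contains an endpoint~$v$ of~$f$. We have three cases.
\begin{itemize}
\item $s_i<48$. Then $b_i=a_i$, and $\|p-v\|\le s_i+12<60$.
\item $s_i\ge48$, and the point $b_i+24u_{i+1}$ of~$e_{i+1}$ is matched to a point beyond~$f$. Then an endpoint of~$f$ is matched to a point between~$b_i$ and $b_i+24u_{i+1}$. This endpoint is within distance~$36$ of~$p$.
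\item $s_i\ge48$, and $b_i+24u_{i+1}$ is matched to a point~$p'$ of~$f$. Then $\|p'-p\|\le36$, while the $j$-th coordinates of~$p$ and~$p'$ differ by at least~$12$. So the $j$-th coordinate changes along~$f$ at a rate of at least~$1/3$. Since $\|p-b_i\|\le6$, the line through~$f$ has a point~$z$ within distance~$18$ of~$p$ with the same $j$-th coordinate as~$b_i$. If $z\notin f$, an endpoint of~$f$ lies between~$p$ and~$z$. If $z\in f$, then~$z$ is marked, because
\[
\|z-v\|\le18+(3s_i/2+12)<6\lambda+30\le8\lambda.
\]
\end{itemize}

Finally, let $\tau_0$ and~$\tau_\ell$ be the first and last parameters of~$X$. Let~$\sigma_i$ be the marked parameter nearest to~$\tau_i$, breaking ties downwards. Then $\sigma_0\le\dots\le\sigma_\ell$, and the part of~$X$ between $\tau_i$ and~$\sigma_i$ is a segment of length at most~$60$. For $i\le i'$, it follows that $X\langle\tau_i,\tau_{i'}\rangle$ and $X\langle\sigma_i,\sigma_{i'}\rangle$ are within Fr\'echet distance~$60$. Indeed, we may move one parameter along~$X$ and match its projections onto the two intervals. Therefore
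\[
d_F\bigl(b_i\ldots b_{i'},\,X\langle\sigma_i,\sigma_{i'}\rangle\bigr)\le50+6+60=116.
\]
The second curve is a window of~$X^+$. It is a single vertex when $i=i'$, and it is all of~$X^+$ when $i=0$ and $i'=\ell$. Hence~$B$ is $116$-aligned with~$X^+$.
\end{proof}

\subsection{Search tree}\label{section:tree}

We now store a set~$\mathcal X$ of~$n$ curves with at most~$L$ vertices each. Given a query~$B$ that is $1$-aligned with some curve in~$\mathcal X$, we wish to return a curve close to~$B$. We assume that~$B$ has exactly~$\kappa$ vertices, and that~$\kappa$ and~$d$ are powers of two. Repeating the last vertex of~$B$ and appending zero coordinates changes no distance and preserves alignment.

Write~$B$ as an array of~$d\kappa$ numbers, one vertex after another, and let $H=\log(d\kappa)$. For $0\le h\le H$, a \emph{level-$h$ word} is an array of~$2^h$ numbers. If $2^h\le d$, we read it as a point and let $\dist$ be the $\ell_\infty$ distance. If $2^h\ge d$, we read it as a curve with $2^h/d$ vertices. The two readings agree when $2^h=d$, and Fact~\ref{fact:basic}b holds for the concatenation of two words at every level. The \emph{level-$h$ blocks} of~$B$ are the words obtained by cutting its array into consecutive parts of length~$2^h$.

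If $2^h\le d$, the \emph{level-$h$ fragments} of a curve $X\in\mathcal X$ are the level-$h$ blocks of its vertices. If $2^h>d$, they are its windows. Thus, if~$B$ is $1$-aligned with~$X$, then every block of~$B$ is within distance~$1$ of a fragment of~$X$ of the same level. Set
\[
g=\lceil7/\rho\rceil,\qquad M=\max\{g,\ dL^2,\ d\kappa\},\qquad T=M^g,\qquad r_h=1+2gh.
\]
Each curve has at most~$M$ fragments per level, and $H\le M$.

Each node of the tree stores, for every level~$h$, a \emph{dictionary} of at most~$T$ words. The query tries to approximate each of its level-$h$ blocks by a dictionary word, within distance~$r_h$. If it succeeds at every level, then all of~$B$ is close to one of~$T$ words, and we answer from a table. If it fails, the failure identifies a small subset of the curves that contains every curve aligned with~$B$. Concatenating words squares the size of a dictionary, so the main step is to shrink it again.

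\subsubsection{Thinning a dictionary}

\begin{lemma}\label{lemma:thinning}
Let $S\subseteq\mathcal X$ have size~$s$ and let $r\ge0$. Let~$W$ be a set of at most~$N$ level-$h$ words, where~$N$ is a multiple of~$M$. In $s(NM)^{O(1)}$ time we can compute a set $W'\subseteq W$ of at most $N/M$ words, and a bucket $S_w\subseteq S$ of at most $sM^2/N$ curves for each $w\in W\setminus W'$, with the following property.

Let~$B$ be $1$-aligned with $X\in S$. Let~$q$ be a level-$h$ block of~$B$, and let $w\in W$ satisfy $\dist(q,w)\le r$. If no word of~$W'$ is within distance $r+2$ of~$q$, then $X\in S_w$.
\end{lemma}

\begin{proof}
Consider the at most~$sM$ level-$h$ fragments of the curves in~$S$, counted with multiplicity. A word \emph{covers} a fragment if their distance is at most $r+1$. Pick $N/M$ words greedily, each time taking a word that covers the most fragments not yet covered. Stop early if~$W$ is exhausted. Let~$W'$ be the set of picked words, and call a fragment \emph{exposed} if no word of~$W'$ covers it. For $w\in W\setminus W'$, let~$S_w$ consist of the curves that have an exposed fragment covered by~$w$.

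Suppose $w\in W\setminus W'$ covers~$c$ exposed fragments. Since~$w$ was available in every round, each round covered at least~$c$ new fragments. Hence $cN/M\le sM$, and $|S_w|\le c\le sM^2/N$.

Now let $B$, $X$, $q$ and~$w$ be as in the statement, and note that $w\notin W'$. Choose a fragment~$y$ of~$X$ with $\dist(q,y)\le1$. Then~$w$ covers~$y$. If a word of~$W'$ covered~$y$, that word would be within distance $r+2$ of~$q$. So~$y$ is exposed, and $X\in S_w$. The running time follows from Fact~\ref{fact:basic}c.
\end{proof}

The radius grows from~$r$ to $r+2$, and not to a multiple of~$r$, because we never use the distance between the old word and the new one. The block is compared with the new word directly, and the unknown neighbour guarantees that such a word exists unless the bucket is correct.

\subsubsection{Constructing the tree}

The root represents~$\mathcal X$. A node that represents a set~$S$ of $s\ge1$ curves is constructed as follows.

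\emph{Level zero.} Sort the at most~$sM$ level-$0$ fragments of~$S$, which are real numbers. Let the dictionary~$D_0$ consist of every $(\lfloor sM/T\rfloor+1)$-th number in this order. Then $|D_0|\le T$, and~$D_0$ cuts the line into at most $T+1$ open intervals. The bucket of an interval consists of the curves that have a fragment in it. It contains at most $sM/T$ curves.

\emph{Level $h\ge1$.} Let $W_{h,0}=\{ww':w,w'\in D_{h-1}\}$, which has at most~$M^{2g}$ words. For $i=0,\ldots,g-1$, apply Lemma~\ref{lemma:thinning} with
\[
W=W_{h,i},\qquad N=M^{2g-i},\qquad r=r_{h-1}+2i,
\]
to obtain $W_{h,i+1}=W'$ and a family of buckets. Set $D_h=W_{h,g}$, so that $|D_h|\le T$.

\emph{Answer table.} For each $w\in D_H$, store a curve of~$S$ within distance $r_H+1$ of~$w$, if there is one.

\emph{Children.} The node stores the sets~$W_{h,i}$, and has one child for each nonempty bucket created above. The child represents that bucket.

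Every bucket has at most $s/2$ curves, so the depth is at most $\log n$. Next, we bound the total size. One application of Lemma~\ref{lemma:thinning} has $N\ge T$, and hence $N^\rho\ge M^7$. Its buckets satisfy
\[
\sum_w|S_w|^{1+\rho}\le N\left(\frac{sM^2}{N}\right)^{1+\rho}\le\frac{M^4}{N^\rho}\,s^{1+\rho}\le\frac{s^{1+\rho}}{M^3}.
\]
The level-zero buckets contribute at most $2T(sM/T)^{1+\rho}$, which is also at most $s^{1+\rho}/M^3$. There are $1+gH\le1+M^2$ families of buckets, and $M\ge7$. So the sum of $|S'|^{1+\rho}$ over the children~$S'$ of~$S$ is at most $s^{1+\rho}/2$. Summing over the depths gives
\begin{equation}\label{equation:size}
\sum_{\text{nodes }S}|S|^{1+\rho}\le2n^{1+\rho}.
\end{equation}

\subsubsection{Answering a query}

At the current node, we process the levels of~$B$ in increasing order. Whenever we descend into a bucket, we start afresh at the corresponding child. If that bucket is empty, we return nothing.

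At level zero, assign to each number~$x$ of~$B$ a word of~$D_0$ within distance~$1$. If some~$x$ has no such word, descend into the bucket of the interval that contains~$x$.

At level $h\ge1$, first assign to each block the concatenation of the words assigned to its two halves. By Fact~\ref{fact:basic}b, this is a word of~$W_{h,0}$ within distance~$r_{h-1}$. Then, for $i=0,\ldots,g-1$, scan $W_{h,i+1}$ to assign to each block a word within distance $r_{h-1}+2i+2$. If some block has no such word, descend into the bucket of its current word $w\in W_{h,i}$ from step~$i$. Otherwise, after~$g$ steps, every block has a word of~$D_h$ within distance~$r_h$.

If level~$H$ is completed, then~$B$ has been assigned a word $w\in D_H$. We return the entry of~$w$ in the answer table, or nothing if there is no entry.

Next, we prove correctness. Any returned curve is within distance $r_H+1$ of a word that is within distance~$r_H$ of~$B$. So it is within distance $2r_H+1$ of~$B$. It remains to show that a curve is returned whenever~$B$ is $1$-aligned with some $X\in\mathcal X$. Suppose that~$X$ belongs to the current node. We have three cases.
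\begin{itemize}
\item We descend at level zero because of a number~$x$. The curve~$X$ has a fragment $y\in[x-1,x+1]$, and this interval contains no word of~$D_0$. So~$x$ and~$y$ lie in the same open interval, and~$X$ is in its bucket.
\item We descend at a level $h\ge1$. Then~$X$ is in the chosen bucket by Lemma~\ref{lemma:thinning}.
\item We complete level~$H$ with a word~$w$. Then $\dist(X,w)\le1+r_H$, so~$w$ has an entry in the table.
\end{itemize}
Thus~$X$ stays in the current node until a curve is returned. This gives the following theorem.

\begin{theorem}[Search tree]\label{theorem:tree}
A set of~$n$ curves with at most~$L$ vertices in~$\mathbb R^d$ can be preprocessed in $n^{1+\rho}M^{O(1/\rho)}$ time and space for the following query, which takes $O(M^{O(1/\rho)}\log n)$ time. Given a curve~$B$ with~$\kappa$ vertices, the query returns either nothing or a stored curve within distance $3+4g\log(d\kappa)$ of~$B$. It returns a curve whenever~$B$ is $1$-aligned with a stored curve.
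\end{theorem}

\begin{proof}
Correctness was shown above. A node stores $M^{O(g)}$ numbers and pointers, and a node with~$s$ curves is constructed in $O(M^{O(g)}s\log(2s))$ time. Inequality~\eqref{equation:size} now bounds the space and the preprocessing time. A query visits at most $1+\log n$ nodes. At each node it makes $M^{O(g)}$ comparisons between a block and a word, and each comparison takes $M^{O(1)}$ time.
\end{proof}

\subsection{Complete approximate decider}\label{section:complete}

\begin{theorem}[Approximate decider]\label{theorem:decider}
Let $r>0$. Consider~$n$ curves in~$\mathbb R^d$, each with at most~$m$ vertices and diameter at most~$\Delta r$. For queries with at most~$k$ vertices, there is an $O(\rho^{-1}\log(kd))$-approximate decider with $O(n^{1+\rho}\Phi)$ space, $O((n^{1+\rho}+nm\log m)\Phi)$ preprocessing time and $O(\Phi\log n)$ query time. Here $\Phi=(kd\log\Delta)^{O(1/\rho)}$ for the continuous distance, and $\Phi=(kd)^{O(1/\rho)}$ for the discrete distance.
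\end{theorem}

\begin{proof}
Let $r=1$. Simplify each stored curve~$P$ as in Section~\ref{section:simplification}, and discard it as soon as its simplification~$X$ has more than~$k$ vertices. A discarded curve is at distance more than~$1$ from every query. If $\dist(P,Q)\le1$, then~$X$ is retained and $\dist(X,Q)\le6$.

For the discrete distance, $Q$ is then $6$-aligned with~$X$. We build the search tree on the simplified curves, with~$6$ as the unit of length, and query it with~$Q$.

For the continuous distance, rescale so that $d_F(X,Q)\le1$. If~$Q$ has diameter more than $\Delta+2$, we report~$(ii)$. Otherwise, the curve~$B$ of Lemma~\ref{lemma:alignment} is $116$-aligned with~$X^+$. We build the search tree on the curves~$X^+$, with~$116$ as the unit of length, and query it with~$B$. Here $L=O(kd\log\Delta)$.

In both cases $\kappa\le2k$. If the tree returns nothing, then~$(ii)$ is correct. If it returns a curve, we return the corresponding original curve. Simplification and alignment change distances by~$O(1)$, so this curve is within distance $O(g\log(kd))$ of~$Q$. The resource bounds follow from Lemmas~\ref{lemma:simplification} and~\ref{lemma:alignment} and Theorem~\ref{theorem:tree}.
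\end{proof}

\section{Optimisation data structure}\label{section:optimisation}

In Section~\ref{section:radius} we search over the radius to find an approximate nearest neighbour. In Section~\ref{section:consequences} we derive two consequences.

\subsection{Approximating the nearest neighbour}\label{section:radius}

Suppose that all coordinates, including those of the query, are integers in $[-U,U]$ with $U\ge4$. Every distance is then at most~$2U$. We also need a lower bound on nonzero distances.

\begin{fact}[\cite{AG}]\label{fact:critical}
The Euclidean Fr\'echet distance between two curves is one of the following: a distance between two endpoints; a distance between a vertex and an edge; or the common distance from two distinct vertices of one curve to a point on an edge of the other.
\end{fact}

For integer coordinates, a nonzero value of the first or third kind is at least~$1/2$. A nonzero value of the second kind is either a distance between two vertices, or the square root of a positive integer divided by the Euclidean length of an edge. It is therefore at least $1/(2U\sqrt d)$. Hence every nonzero distance under the $\ell_\infty$ norm is at least $1/(2Ud)$. The same bound is immediate for the discrete distance.

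\begin{theorem}\label{theorem:main}
Fix $\rho\in(0,1]$, and let $\Phi=(kd\log U)^{O(1/\rho)}$. Consider~$n$ curves in $(\mathbb R^d,\ell_\infty)$ with at most~$m$ vertices each and integer coordinates in $[-U,U]$. In $O((n^{1+\rho}+nm\log m)\Phi)$ time, one can deterministically construct a data structure of size $O(n^{1+\rho}\Phi)$ with the following guarantee. Given a curve~$Q$ with at most~$k$ vertices and integer coordinates in $[-U,U]$, it returns in $O(\Phi\log n)$ time the index of a stored curve~$P$ with
\[
\dist(P,Q)\le O\bigl(\rho^{-1}\log(kd)\bigr)\cdot\min_{P'}\dist(P',Q),
\]
where~$P'$ ranges over the stored curves. This holds for both the continuous and the discrete Fr\'echet distance.
\end{theorem}

\begin{proof}
Let $\alpha\ge1$ be the factor of Theorem~\ref{theorem:decider}, and let $r_{\min}=1/(4\alpha Ud)$. Build a decider for each radius $r_{\min},2r_{\min},4r_{\min},\ldots$, up to the first that exceeds~$2U$. Both the number of deciders and $\log\Delta$ are $O(\log(\alpha Ud))$, which gives the resource bounds. We query all deciders, and return the curve found at the smallest radius that yields one.

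Let~$r^*$ be the distance to the nearest neighbour. Every decider with radius at least~$r^*$ yields a curve. If $r^*>0$, then $r^*>r_{\min}$, so some radius lies in $[r^*,2r^*)$ and our answer is within distance $2\alpha r^*$. If $r^*=0$, our answer is within distance $\alpha r_{\min}<1/(2Ud)$, and so it is at distance zero.
\end{proof}

For constant~$d$, all norms on~$\mathbb R^d$ are equivalent. Theorem~\ref{theorem:main} therefore gives the factor $O(\rho^{-1}\log k)$ for the Euclidean norm, as stated in the introduction.

\subsection{High dimensions and subcurves}\label{section:consequences}

For large~$d$, a random projection avoids the factor~$\sqrt d$. Random projections of curves were studied by Psarros and Rohde~\cite{PR}. We need only the following standard bound.

\begin{fact}[see~\cite{CW}]\label{fact:projection}
Let~$V$ be a subspace of~$\mathbb R^d$ of dimension at most~$3$, and let $0<\delta<1/2$. Let~$G$ be a $t\times d$ matrix of independent random signs, for a sufficiently large $t=O(\log(1/\delta))$. With probability at least $1-\delta$, the map $t^{-1/2}G$ changes the Euclidean length of every vector in~$V$ by a factor of at most~$2$.
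\end{fact}

\begin{corollary}\label{corollary:euclid}
For the Euclidean norm in any dimension, there is a randomised data structure with approximation factor $O(\rho^{-1}\sqrt t\log(kt))$, where $t=O(\log(nmk))$. It has the bounds of Theorem~\ref{theorem:main} with $\Phi=d\,(kt\log(dU))^{O(1/\rho)}$, and each fixed query succeeds with probability at least $1-1/n$.
\end{corollary}

\begin{proof}
Fix~$Q$. The differences between points on a given stored edge and points on a given edge of~$Q$ lie in a subspace of dimension at most~$3$. There are at most $nmk$ such subspaces. Apply Fact~\ref{fact:projection} with $\delta=1/(3n^2mk)$. With probability at least $1-1/n$, the map $t^{-1/2}G$ preserves the cost of every matching between~$Q$ and a stored curve up to a factor of~$2$. The images under~$G$ have integer coordinates in $[-dU,dU]$. Apply Theorem~\ref{theorem:main} to these images in~$\mathbb R^t$, where the change of norm costs a factor of~$\sqrt t$.
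\end{proof}

Finally, we return to the setting in which one long curve is preprocessed, now with no assumption on its shape.

\begin{corollary}\label{corollary:subcurve}
Let~$P$ be any curve with~$n$ vertices in~$\mathbb R^d$, let $r>0$, and let $\Phi=(kd)^{O(1/\rho)}$. In $O(n^{1+\rho}\Phi)$ time and space, one can preprocess~$P$ for the following query under the discrete Fr\'echet distance, which takes $O(\Phi\log n)$ time. Given a curve~$Q$ with at most~$k$ vertices, either return a window of~$P$ within distance $O(\rho^{-1}\log(kd))\,r$ of~$Q$, or correctly report that no window is within distance~$r$.
\end{corollary}

\begin{proof}
Let $r=1$, and let~$P'$ be the discrete simplification of~$P$ from Section~\ref{section:simplification}. Store the at most $n(k+1)$ windows of~$P'$ with at most $k+1$ vertices in the decider of Theorem~\ref{theorem:decider}, with radius~$3$. Each of them is within distance~$2$ of the window of~$P$ that has the same first and last vertex.

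Conversely, suppose that $p_i\ldots p_j$ is within distance~$1$ of~$Q$. It contains at most~$k$ kept vertices, since consecutive kept vertices cannot share a partner. If~$p_i$ is not kept, add the last kept vertex before it. These vertices form a stored window within distance~$2$ of $p_i\ldots p_j$, and hence within distance~$3$ of~$Q$.
\end{proof}

\section{Conclusion}

We have shown that arbitrary curves admit $O(\log k)$-approximate nearest neighbour search under the Fr\'echet distance, with space close to linear in~$n$, query time logarithmic in~$n$, and a polynomial dependence on~$k$. Our structure does not speed up the comparison of two curves, and the polynomial in~$k$ has a large degree, of order~$1/\rho$.

We do not know whether the approximation factor is optimal. Can it be lowered to $O(\log\log k)$, as in~$\ell_\infty^k$, or is the Fr\'echet distance strictly harder? It is also open whether the query time can be made nearly-linear in~$k$, and whether the dependence on the bit length can be removed for the continuous distance.

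\end{document}
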